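\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}
\title[Two-term asymptotics for the buckling problem]{Two-term spectral asymptotics for the buckling problem on Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the remainder in Weyl's law for the buckling eigenvalues has exact order $z^{(d-1)/2}$ on every bounded Lipschitz domain of $\R^d$, $d\ge2$. We establish the two-term formula conjectured by Buoso, Luzzini, Provenzano and Stubbe whenever the periodic billiard orbits have measure zero, and in general we bound the deviation from it explicitly in terms of these orbits. For Riesz means of any positive order the two-term formula holds with no dynamical assumption. The proofs also apply to the Dirichlet Laplacian and extend the theorems of Seeley and Ivrii to Lipschitz domains.
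\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

Let $\Omega\subset\R^d$, $d\ge2$, be a domain of finite measure $|\Omega|$. The buckling problem on $\Omega$ is
\begin{equation}\label{buckling}
\begin{cases}
\Delta^2v=-\sigma\Delta v&\text{in }\Omega,\\
v=\partial_\nu v=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\nu$ is the outer normal. A solution is a function $v\in H^2_0(\Omega)$ with $\int_\Omega\Delta v\Delta\phi=\sigma\int_\Omega\nabla v\cdot\nabla\phi$ for all $\phi\in H^2_0(\Omega)$. We list the eigenvalues with multiplicity as $0<\sigma_1\le\sigma_2\le\cdots$, and we study the counting function and the Riesz means
\[
N(z)=\#\{j:\sigma_j<z\},\qquad R_p(z)=\sum_j(z-\sigma_j)_+^p\quad(p>0).
\]
Let $B_d$ be the volume of the unit ball of $\R^d$, and put
\[
L_d=(2\pi)^{-d}B_d,\qquad L_{p,d}=\frac{\Gamma(p+1)}{(4\pi)^{d/2}\Gamma(p+1+\frac d2)},\qquad
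\kappa_d=\frac14+\frac{\Gamma(\frac d2)}{2\sqrt\pi\,\Gamma(\frac{d+1}2)} .
\]

The main theorem of Buoso, Luzzini, Provenzano and Stubbe \cite{BLPS} is that $N(z)=L_d|\Omega|z^{d/2}+o(z^{d/2})$. Friedlander \cite{Fr} gave another proof. On bounded Lipschitz domains the remainder is known to be $O(z^{d/2-1/4})$, by work of Kozlov (see \cite{AGMT}). For smooth domains better remainders are available; see \cite{Gr} and the survey \cite{AGMST}. It is conjectured in \cite{BLPS} that on smooth bounded domains
\begin{equation}\label{conj}
N(z)=L_d|\Omega|z^{\frac d2}-\kappa_dL_{d-1}|\partial\Omega|z^{\frac{d-1}2}+o\big(z^{\frac{d-1}2}\big),
\end{equation}
where $|\partial\Omega|$ is the surface measure. This is known for balls \cite{AGMT,BLPS}, and we know of no proof for other domains. Heat trace expansions for the planar problem are discussed in \cite{Liu}.

In a Lipschitz domain the billiard map is defined almost everywhere and preserves a natural finite measure (Section \ref{ssec:billiards}). Let $p_m$ be the proportion, for this measure, of the points of least period $m$. Our main result is the following.

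\begin{thm}\label{main}
Let $\Omega$ be a bounded Lipschitz domain in $\R^d$, $d\ge2$. Then
\begin{equation}\label{main-ineq}
\limsup_{z\to+\infty}\left|\frac{N(z)-L_d|\Omega|z^{\frac d2}}{L_{d-1}|\partial\Omega|z^{\frac{d-1}2}}+\kappa_d\right|\le\sum_{m\ge3}\frac{p_m}{2m}\le\frac16 .
\end{equation}
In particular, the remainder in Weyl's law is always eventually negative and of exact order $z^{(d-1)/2}$, and \eqref{conj} holds if the periodic billiard orbits have measure zero.
\end{thm}

The last condition is satisfied, for instance, by polyhedra, by strictly convex analytic domains and by generic smooth domains; see \cite{PS,SV}. For Riesz means it is not needed.

\begin{thm}\label{riesz}
Let $\Omega$ be a bounded Lipschitz domain in $\R^d$, $d\ge2$. For every $p>0$, as $z\to+\infty$,
\[
R_p(z)=L_{p,d}|\Omega|z^{p+\frac d2}-\kappa_dL_{p,d-1}|\partial\Omega|z^{p+\frac{d-1}2}+o\big(z^{p+\frac{d-1}2}\big).
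\]
\end{thm}

We do not prove \eqref{conj} for every smooth domain. Theorem \ref{main} reduces that statement to Ivrii's conjecture that the periodic orbits of a smooth Euclidean billiard have measure zero. This conjecture is open, and so is the unconditional analogue of \eqref{conj} for the Laplacian.

For the Dirichlet Laplacian on smooth domains, the remainder $O(z^{(d-1)/2})$ is due to Seeley \cite{Se}, and the second term, under the same dynamical condition, to Ivrii \cite{Iv}. Bronstein and Ivrii \cite{BI} treat $C^1$ boundaries with a Dini-type condition. On Lipschitz domains Courant's classical method gives the remainder $O(z^{(d-1)/2}\log z)$, and Frank and Larson \cite{FL} proved the analogue of Theorem \ref{riesz}. Our proof of Theorem \ref{main} also gives the next result, which appears to be new at this level of regularity.

\begin{thm}\label{dirichlet}
Let $\Omega$ be a bounded Lipschitz domain in $\R^d$, $d\ge2$. Then \eqref{main-ineq} holds for the counting function of the eigenvalues $\lambda_j$ of the Dirichlet Laplacian, with $\frac14$ in place of $\kappa_d$. In particular, P\'olya's inequality $L_d|\Omega|\lambda_j^{d/2}\ge j$ holds for all but finitely many $j$.
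\end{thm}

For simply connected planar domains, Tang and Wang \cite{TW} have recently obtained P\'olya's inequality for all $j$; see also Baur's exact formula for the Dirichlet counting function of a rectifiable Jordan domain \cite{Ba}. Finally, we get a rate in the main theorem of \cite{BLPS} in its full generality.

\begin{cor}\label{finite}
Let $\Omega$ be a domain of finite measure in $\R^d$, $d\ge2$. For all $z>0$,
\[
\big|N(z)-L_d|\Omega|z^{\frac d2}\big|\le C_d\,z^{\frac d2}\int_\Omega\frac{dx}{1+\sqrt z\,\dist(x,\partial\Omega)} .
\]
\end{cor}

To prove the theorems we put $z=k^2$ and integrate a spectral function over three zones. At distance $O(1/k)$ from the boundary, a blow-up argument produces the constant $\kappa_d$. At intermediate distances we send each wave packet along the longer part of the chord on which it lies. The resulting error is inversely proportional to the length of the chord. This is integrable by Santal\'o's formula, so no logarithm appears. In the interior we show that high frequency waves follow the billiard flow, although that flow is only measurable.

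Several ingredients have precedents. The decomposition according to the distance from the boundary and the choice of a favorable time direction go back to Seeley and Ivrii. The form of the periodic contribution is modeled on Safarov's results for smooth domains \cite{Sa,SV}. Propagation along almost every trajectory was used for more regular billiards in \cite{GL,ZZ}.

Section \ref{sec:pre} contains preliminaries. Section \ref{sec:bd} deals with the first two zones, and Section \ref{sec:prop} with propagation. In Section \ref{sec:proof} we treat the interior and prove the results stated above.

\section{Preliminaries}\label{sec:pre}

From now on, except in the proof of Corollary \ref{finite}, $\Omega$ is bounded and is locally the epigraph of a Lipschitz function. Constants may depend on $\Omega$. We write $\delta(x)=\dist(x,\R^d\setminus\Omega)$, so that $|\{0<\delta<r\}|\le Cr$, and $e_\xi(x)=e^{i\xi\cdot x}$. Functions on $\Omega$ are extended by zero. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the operator norm, and $J$ is an arbitrary positive integer.

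\subsection{The Krein Laplacian}
We treat the two problems together.

In the \emph{buckling case} let $\kappa=\kappa_d$. Choose real eigenfunctions $v_j$ of \eqref{buckling} with orthonormal gradients, and set $w_j=-\sigma_j^{-1/2}\Delta v_j$. The $w_j$ form an orthonormal basis of $\Delta H^2_0(\Omega)$, whose orthogonal complement in $L^2(\Omega)$ consists of the harmonic functions. Let $Q(x)=\sum_i|q_i(x)|^2$ for an orthonormal basis $\{q_i\}$ of this complement. The mean value property gives $Q\le B_d^{-1}\delta^{-d}$, hence
\begin{equation}\label{bergman}
\int_{\{\delta>r\}}Q\,dx\le Cr^{1-d}.
\end{equation}

In the \emph{Dirichlet case} let $\kappa=\frac14$ and $Q=0$, and let $\sigma_j$, $w_j$ stand for the Dirichlet eigenvalues and real orthonormal eigenfunctions.

In both cases $-\Delta w_j=\sigma_jw_j$ in $\Omega$. We define on $L^2(\R^d)$ the self-adjoint operators $H=\sum_j\sigma_j\langle w_j,\cdot\rangle w_j$ and $H_0=-\Delta$. In the buckling case $H$ is the Krein Laplacian \cite{AGMST,Gr}, extended by zero. Expanding $\Delta\phi$ in the $w_j$ shows that $H\phi=H_0\phi$ for $\phi\in C_c^\infty(\Omega)$. Thus, for $a\in C_c^\infty(\Omega)$ and all $\xi\in\R^d$,
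\begin{equation}\label{quasi}
(H-|\xi|^2)^J(ae_\xi)=e_\xi(-2i\xi\cdot\nabla-\Delta)^Ja,\qquad
\|(\sqrt H-|\xi|)^J(ae_\xi)\|\le C_{a,J},
\end{equation}
and the same holds for $H_0$. Put
\[
\Theta(x,k)=\sum_{\sigma_j<k^2}w_j(x)^2,\qquad\widetilde\Theta=\Theta+Q,\qquad P_k=\one_{[0,k^2)}(H),\qquad P^0_k=\one_{[0,k^2)}(H_0).
\]
Then $N(k^2)=\int_\Omega\Theta(x,k)\,dx$. Computing the Hilbert--Schmidt norms of the operators $P_ka$ and $P_k^0a$ by Plancherel's theorem, we get
\begin{equation}\label{trace}
\int_\Omega|a|^2\big(\widetilde\Theta(x,k)-L_dk^d\big)dx=(2\pi)^{-d}\int_{\R^d}\langle ae_\xi,(P_k-P_k^0)ae_\xi\rangle\,d\xi .
\end{equation}

\subsection{Billiards in Lipschitz domains}\label{ssec:billiards}
A point $y\in\partial\Omega$ is \emph{regular} if the local graph function is differentiable there. This holds almost everywhere for the surface measure $dS$. At such a point let $n=n(y)$ be the inner unit normal. For $\omega\in\Sp$ set $\omega'=\omega-(\omega\cdot n)n$ and $\omega^*=\omega-2(\omega\cdot n)n$. On $S\Omega=\Omega\times\Sp$, let $\ell^+(x,\omega)$ be the first $t>0$ with $x+t\omega\notin\Omega$. The length of the chord through $x$ is $\ell(x,\omega)=\ell^+(x,\omega)+\ell^+(x,-\omega)$.

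Fix $\omega$ and apply the area formula to the projection of $\partial\Omega$ onto $\omega^\perp$, whose Jacobian is $|\omega\cdot n|$. It shows that almost every line parallel to $\omega$ meets $\partial\Omega$ in finitely many points, all regular, and crosses it transversally. It also shows that $dx=|\omega\cdot n|\,dS(y)\,ds$ when the points of a chord are written as $x=y+s\omega$, where $y$ may be taken to be either the entry point or the exit point.

Consider the set $\{(y,\omega):\omega\cdot n(y)>0\}$ with the measure $d\mu=\omega\cdot n\,dS\,d\omega$, of total mass $B_{d-1}|\partial\Omega|$. The billiard map $\beta$ follows a chord to its end and replaces $\omega$ by $\omega^*$. By the preceding remarks it is invertible and measure preserving, up to null sets. We let $p_mB_{d-1}|\partial\Omega|$ be the measure of the set of points of least period $m$. Clearly $p_1=0$. Also $p_2=0$, since orbits of period two are normal to the boundary.

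By Poincar\'e recurrence, almost every trajectory has finitely many reflections in bounded time. So the unit speed billiard flow $\Phi^t$ is defined almost everywhere on $S\Omega$ and preserves $dx\,d\omega$. Let $T(x,\omega)\in(0,\infty]$ be its least period. On the set of least $\beta$-period $m$ we have $T=\sum_{i<m}\ell\circ\beta^i$, so $\ell/T$ has mean $1/m$ there, by invariance of $\mu$. Integrating first along chords, we obtain Santal\'o's formula and a variant of it:
\begin{equation}\label{santalo}
\int_{S\Omega}\frac{dx\,d\omega}{\ell}=B_{d-1}|\partial\Omega|,\qquad
\int_{S\Omega}\frac{dx\,d\omega}{T}=\int\frac\ell T\,d\mu=B_{d-1}|\partial\Omega|\sum_{m\ge3}\frac{p_m}m .
\end{equation}

\subsection{Cut-off functions and majorants}
Let $\eta_r$ be the square of the convolution of $\one_{\{\delta>2r\}}$ with a standard radial mollifier supported in $B(0,r)$. Then $\eta_r=0$ where $\delta\le r$, $\eta_r=1$ where $\delta\ge3r$, and $|\nabla^J\eta_r|\le C_Jr^{-J}$.

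We use Beurling's extremal functions (see \cite{Va}). For each $\tau>0$ there are bounded continuous functions $\mathsf B^\pm_\tau$ on $\R$, with Fourier transforms supported in $[-\tau,\tau]$, such that
\begin{equation}\label{beurling}
\mathsf B_\tau^-\le\one_{(-\infty,0)}\le\mathsf B^+_\tau,\qquad\int_\R\big|\mathsf B^\pm_\tau-\one_{(-\infty,0)}\big|=\frac\pi\tau .
\end{equation}

\section{The spectral function near the boundary}\label{sec:bd}

In this section we compute the contribution of the layer $\delta\lesssim1/k$, and we show that the zone $1/k\ll\delta\ll1$ contributes only to the volume term.

\subsection{The boundary layer}

\begin{lem}\label{apriori}
For $0<s\le1$ we have $\limsup_{k\to\infty}k^{1-d}\int_{\{\delta<s/k\}}\Theta(x,k)\,dx\le Cs$.
\end{lem}

\begin{proof}
In the Dirichlet case $\Theta\le Ck^d$, by comparison with the free heat kernel. In the buckling case it suffices, by summing over $k,k/2,k/4,\dots$, to show that
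\begin{equation}\label{dyadic}
\int_{\{\delta<s/k\}}\big(\Theta(x,k)-\Theta(x,k/2)\big)dx\le Csk^{d-1}\qquad(k\ge k_0).
\end{equation}
We dilate $\Omega$ by the factor $k$ and consider only the indices $j$ with $\frac14\le\sigma_j<1$.

Testing the equation with $\zeta^4v_j$, where $\zeta$ is a cut-off function, gives $\|v_j\|_{H^2(B(x,2))}\le C\|v_j\|_{H^1(B(x,3))}$. If $B(x,3)\subset k\Omega$, we may first subtract from $v_j$ its mean. Otherwise $v_j$ vanishes on a fixed proportion of $B(x,4)$. By Poincar\'e's inequality,
\[
\|\nabla v_j\|_{H^1(B(x,2))}\le C\|\nabla v_j\|_{L^2(B(x,4))}\qquad(x\in\R^d),
\]
and if $x\in\partial(k\Omega)$ the same bound holds for $\|v_j\|_{H^2(B(x,2))}$.

Let $A=\sup_x\sum_j\|\nabla v_j\|^2_{L^2(B(x,2))}$, which is finite. By Rellich's theorem, vector fields on a ball of radius $2$ satisfy $\|V\|^2\le\|\mathsf FV\|^2+\eps\|V\|_{H^1}^2$, with an orthogonal projection $\mathsf F$ of finite rank $C_\eps$. Bessel's inequality for the $\nabla v_j$ yields $A\le C_\eps+C\eps A$. Hence $A\le C$.

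We now use translations, in the manner of \cite{Sv}. Let $x\in\partial(k\Omega)$ and $u=\zeta v_j$, where $\zeta\in C_c^\infty(B(x,2))$ equals $1$ on $B(x,\frac32)$. For $\phi\in H_0^2(k\Omega)$, testing the equation with $\zeta\phi$ gives
\[
\Big|\int\Delta u\Delta\phi\Big|\le C\|v_j\|_{H^2(B(x,2))}\|\phi\|_{H^1}.
\]
Let $u_s$ be $u$ translated upwards by $Cs$ in the local chart, so that $u_s\in H^2_0(k\Omega)$ vanishes within distance $s$ of the boundary. Since $\|\Delta u_s\|=\|\Delta u\|$,
\[
\|\Delta(u_s-u)\|^2=-2\int\Delta u\,\Delta(u_s-u)\le Cs\|v_j\|^2_{H^2(B(x,2))}.
\]
Therefore the integral of $\sum_jw_j^2$ over the part of $B(x,\frac32)$ within distance $s$ of the boundary is at most $Cs$. The layer is covered by $Ck^{d-1}$ such balls, and \eqref{dyadic} follows.
\end{proof}

Let $\vartheta(\xi)=\arctan(\xi_d/|\xi'|)$ in the buckling case and $\vartheta=0$ in the Dirichlet case, where $\xi=(\xi',\xi_d)$. For $0\le\eps<1$ put
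\[
\Theta_+^\eps(t)=(2\pi)^{-d}\int_{\eps<|\xi|<1}\big(1-\cos(2\xi_dt-2\vartheta(\xi))\big)d\xi .
\]

\begin{lem}\label{blowup}
If $\delta(x)\ge s/k$, then $\Theta(x,k)\le C_sk^d$. If $y$ is regular, $X\cdot n(y)>0$ and $0<\eps<1$, then
\[
k^{-d}\big(\Theta(y+X/k,k)-\Theta(y+X/k,\eps k)\big)\to\Theta_+^\eps(X\cdot n(y))\qquad(k\to\infty).
\]
\end{lem}

\begin{proof}
After a rotation, the domains $\Omega_k=k(\Omega-y)$ converge to $\R^d_+=\{x_d>0\}$: they eventually contain each compact subset of $\R^d_+$ and avoid each compact subset of $\{x_d<0\}$. Let $H_k$ be the operator $H$ of $\Omega_k$. In the Dirichlet case it is standard that $H_k$ converges, in the strong resolvent sense, to the Dirichlet Laplacian $H_+$ of $\R^d_+$ extended by zero.

In the buckling case, let $\mathcal W$ be the Hilbert space of functions $v$, modulo constants, with $\nabla v\in H^1(\R^d)$ and squared norm $\|\Delta v\|^2+\|\nabla v\|^2$. For an open set $O$ let $\mathsf P_O$ be the orthogonal projection onto the closure $\mathcal W_O$ of $C_c^\infty(O)$. Regard $\Delta$ as a bounded map from $\mathcal W$ to $L^2$. The functions $v_j/\sqrt{1+\sigma_j}$ of $\Omega_k$ form an orthonormal basis of $\mathcal W_{\Omega_k}$, so
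\[
(H_k+1)^{-1}=1-\Delta\mathsf P_{\Omega_k}\Delta^*.
\]
Every $v\in\mathcal W$ that vanishes for $x_d<0$ lies in $\mathcal W_{\R_+^d}$: truncate it using Hardy's inequality, translate and mollify. Thus weak limits of elements of $\mathcal W_{\Omega_k}$ lie in $\mathcal W_{\R^d_+}$. Moreover, each function in $C_c^\infty(\R^d_+)$ is eventually in $\mathcal W_{\Omega_k}$. Hence $\mathsf P_{\Omega_k}\to\mathsf P_{\R^d_+}$ strongly.

To identify the limit, let $v=-\mathsf P_{\R^d_+}\Delta^*f$ and $u=f+\Delta v$. Then $u-v$ is harmonic in $\R^d_+$, so $-\Delta u+u=f$ there. After a Fourier transform in $x'$, the function $\hat u-\hat v$ is square integrable in $x_d$ for almost every $\xi'$. It is therefore a multiple of $e^{-|\xi'|x_d}$. As $\hat v=\partial_d\hat v=0$ at $x_d=0$, we find $\partial_d\hat u+|\xi'|\hat u=0$ there. So $H_k\to H_+$ in the strong resolvent sense, where $H_+$ is the direct integral of the operators $-\partial_d^2+|\xi'|^2$ on the half-line with this Robin condition, extended by zero.

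In both cases $H_+$ has no positive eigenvalues. Its normalized generalized eigenfunctions are $2(2\pi)^{-d/2}e^{i\xi'\cdot x'}\sin(\xi_dx_d-\vartheta(\xi))$, $\xi_d>0$.

Let $g$ be a radial mollifier centered at $X$, with radius less than $1$ and less than the distance from $X$ to the boundary. If $-\Delta w=\sigma w$, the mean value property gives $\int gw=\gamma(\sigma)w(X)$, where $\gamma(|\xi|^2)=\int g(X+x)\cos(\xi\cdot x)dx$. We have $\gamma\ge\frac12$ on $[0,1]$. The quantity in the statement therefore equals $\langle g,(\gamma^{-2}\one_{[\eps^2,1)})(H_k)g\rangle$. It converges to the same expression for $H_+$, which is $\Theta^\eps_+(X_d)$. The same identity bounds $k^{-d}\Theta$ by $4\|g\|^2$, which gives the first assertion.
\end{proof}

\begin{prop}\label{layer}
We have
\[
\lim_{R\to\infty}\lim_{k\to\infty}k^{1-d}\int_\Omega(1-\eta_{R/k})\big(\Theta(x,k)-L_dk^d\big)dx=-\kappa L_{d-1}|\partial\Omega|.
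\]
\end{prop}

\begin{proof}
At a regular point, $1-\eta_{R/k}(y+X/k)\to h(X\cdot n/R)$, where $h$ is a fixed smooth function equal to $1$ on $[0,1]$ and to $0$ on $[3,\infty)$. By Lemma \ref{apriori}, removing the set $\{\delta<s/k\}$ and the term $\Theta(x,\eps k)$, with $3R\eps\le1$, changes the normalized integral by $O(s+\eps^{d-1})$ in the limit.

For the rest, use a partition of unity and write $x=(x',\varphi(x')+t/k)$ in each chart, where $\varphi$ is the graph function. Lemma \ref{blowup} and dominated convergence apply, with $X\cdot n=t(1+|\nabla\varphi|^2)^{-1/2}$. Letting $s,\eps\to0$, we see that the inner limit exists and equals
\[
-(2\pi)^{-d}|\partial\Omega|\int_{|\xi|<1}\int_0^\infty h(t/R)\big(\cos2\vartheta\cos2\xi_dt+\sin2\vartheta\sin2\xi_dt\big)dt\,d\xi .
\]
As $R\to\infty$, the function $\int_0^\infty h(t/R)\cos(2\xi_dt)dt$ is an approximate identity in $\xi_d$ of mass $\pi/2$. So the first term contributes $-\frac14L_{d-1}|\partial\Omega|$.

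The function $\int_0^\infty h(t/R)\sin(2\xi_dt)dt$ is bounded by $C/|\xi_d|$ and tends to $1/(2\xi_d)$. In the buckling case $\sin2\vartheta=2\xi_d|\xi'|/|\xi|^2$, and
\[
\int_{|\xi|<1}\frac{|\xi'|}{|\xi|^2}d\xi=2\int_{|\xi'|<1}\arccos|\xi'|\,d\xi'=2B_{d-1}\int_0^{\pi/2}\cos^{d-1}t\,dt=B_{d-1}\frac{\sqrt\pi\,\Gamma(\frac d2)}{\Gamma(\frac{d+1}2)} .
\]
So the second term contributes $-(\kappa-\frac14)L_{d-1}|\partial\Omega|$.
\end{proof}

\subsection{The intermediate zone}
Let $r$ be small and $kr$ large, and put
\[
\alpha=(kr)^{-1/4}\le\tfrac1{40},\qquad s=\alpha^2r .
\]
For $r/2\le\delta(x)\le7r$ we define a version of the chord length that leaves room for diffraction:
\[
\ell^+_\alpha(x,\omega)=\max\{l:\ \delta(x+t\omega)\ge8\alpha(r+t)\text{ for }0\le t\le l\},\qquad
\ell_\alpha(x,\omega)=\max_\pm\ell_\alpha^+(x,\pm\omega).
\]
Note that $\ell^+_\alpha\ge r/4$.

\begin{lem}\label{geometry}
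For such $x$,
\[
\int_{\Sp}\frac{d\omega}{\ell_\alpha(x,\omega)}\le C\Big(\frac\alpha r+\int_{\Sp}\frac{d\omega}{\ell(x,\omega)}\Big).
\]
\end{lem}

\begin{proof}
Since $\Omega$ is Lipschitz, there are constants $r_1,c>0$ and a unit vector $\mathbf e=\mathbf e(x)$ such that $\delta(x'+t\mathbf e)\ge ct$ for $x'\in\Omega\cap B(x,3r_1)$ and $0\le t\le4r_1$. For $r/4\le\tau\le r_1$ let
\[
\mathcal G=\{v\in\R^d:\ |v|\le2,\ x+tv\in\Omega\text{ for }0\le t\le\tau\}.
\]
Each line parallel to $\mathbf e$ meets $\mathcal G$ in an interval. Put $\gamma=80\alpha/c$, which we may assume is at most $1$. By Fubini's theorem, $|\mathcal G\setminus(\mathcal G+\gamma\mathbf e)|\le C\alpha$.

Suppose that $\ell^+(x,\omega)>2\tau$ and $\ell^+_\alpha(x,\omega)<\tau$, and let $1\le\rho\le2$. Then $\rho\omega\in\mathcal G$. If also $\rho\omega\in\mathcal G+\gamma\mathbf e$, then
\[
\delta(x+t\omega)\ge c\gamma t/2=40\alpha t\ge8\alpha(r+t)\qquad(r/4\le t\le\tau),
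\]
which contradicts $\ell_\alpha^+<\tau$. Hence these directions $\omega$ have measure at most $C\alpha$, and so $|\{\ell_\alpha<\tau\}|\le|\{\ell\le4\tau\}|+C\alpha$. We insert this in
\[
\int_{\Sp}\ell_\alpha^{-1}d\omega=\int_{r/4}^\infty|\{\ell_\alpha<\tau\}|\,\tau^{-2}d\tau.
\]
The range $\tau>r_1$ contributes a constant, which is absorbed because $\ell\le\operatorname{diam}\Omega$.
\end{proof}

\begin{lem}\label{packet}
Let $x$ be as above, and let $a\in C_c^\infty(B(x,s))$ satisfy $|\nabla^ja|\le C_js^{-d/2-j}$ for all $j\ge0$. Then for every $\omega\in\Sp$,
\[
\int_0^\infty\big|\langle ae_{\rho\omega},(P_k-P^0_k)ae_{\rho\omega}\rangle\big|\rho^{d-1}d\rho\le Ck^{d-1}\Big(\frac1{\ell_\alpha(x,\omega)}+\frac\alpha r\Big).
\]
\end{lem}

\begin{proof}
The constants in this proof do not depend on $\Omega$. By scaling we may take $k=1$, $r=\alpha^{-4}$ and $s=\alpha^{-2}$. For $\rho\notin[\frac12,2]$, the identity in \eqref{quasi} and Chebyshev's inequality bound the scalar product by $C_J((1+\rho)s)^{-2J}$. This range contributes $O(\alpha^5)=O(\alpha/r)$.

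Let $\frac12\le\rho\le2$. We assume $\ell_\alpha=\ell^+_\alpha(x,\omega)$; in the other case time is reversed. Let $\tilde a$ be obtained from $a$ by a smooth Fourier cut-off that is supported in $|\xi|\le\alpha$ and equals $1$ for $|\xi|\le\alpha/2$. Then $\|a-\tilde a\|\le C_J(\alpha s)^{-J}=C_J\alpha^J$. Put $u(t)=e^{-itH_0}(\tilde ae_{\rho\omega})$ for $t\ge0$.

With $Y=y-x-2t\rho\omega$, the value $u(t,y)$ is a unimodular factor times $\int b(\xi)e^{i(\xi\cdot Y-t|\xi|^2)}d\xi$. Here $b$ is supported in $|\xi|\le\alpha$ and $|\nabla^jb|\le C_js^{d/2+j}$. In the region $|Y|\ge4\alpha(r+t)$, the gradient of the phase has length at least $|Y|/2$, its Hessian is $O(s|Y|)$, and $s/|Y|\le(r+t)^{-1/4}$. Integration by parts gives $|u|+|\nabla u|\le C_Js^{d/2}(s/|Y|)^J$ there. So the $H^1$ norm of $u(t)$ on this region is $O((r+t)^{-J})$ for every $J$.

Let $\tau=\ell_\alpha/8$. Let $\chi_t$ be a fixed smooth function of $Y/(\alpha(r+t))$ that equals $1$ off this region and is supported in $|Y|<8\alpha(r+t)$. For $0\le t\le2\tau$ we have $\chi_tu(t)\in C^\infty_c(\Omega)$, and hence $\|(i\partial_t-H)(\chi_tu)\|\le C_J(r+t)^{-J}$. Duhamel's formula gives
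\[
\|e^{-i(t-t')H}u(t')-u(t)\|\le C_J(r+t')^{-J}\qquad(0\le t'\le t\le2\tau).
\]
Put $\psi=u(\tau)$. The case $t'=0$ shows that
\[
\langle ae_{\rho\omega},(P_1-P_1^0)ae_{\rho\omega}\rangle=\langle\psi,(P_1-P_1^0)\psi\rangle+O(\alpha^5).
\]
The case $t'=\tau$ and complex conjugation show that
\[
|\langle\psi,(e^{-itH}-e^{-itH_0})\psi\rangle|\le C_J(r+\tau)^{-J}\qquad(|t|\le\tau).
\]
The functions $F_\pm(\lambda)=\mathsf B^\pm_\tau(\lambda-1)-\mathsf B^\mp_\tau(\lambda+1)$ satisfy $F_-\le\one_{[-1,1)}\le F_+$. Their Fourier transforms are supported in $[-\tau,\tau]$ and have $L^1$ norm $O(1+\tau)$. Therefore
\[
|\langle\psi,(P_1-P_1^0)\psi\rangle|\le\langle\psi,(F_+-F_-)(H_0)\psi\rangle+C\alpha^5
=\int|\mathcal F\tilde a(\xi)|^2(F_+-F_-)(|\rho\omega+\xi|^2)d\xi+C\alpha^5,
\]
where $\mathcal F$ is the unitary Fourier transform. For $|\xi|\le\alpha$ we have $\partial_\rho|\rho\omega+\xi|^2\ge\frac12$. Since $\int(F_+-F_-)=4\pi/\tau$, integration in $\rho$ completes the proof.
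\end{proof}

Let $I(r)=\int_{\{0<\delta\le7r\}}\int_{\Sp}\ell^{-1}d\omega\,dx$. By \eqref{santalo}, $I(r)\to0$ as $r\to0$.

\begin{prop}\label{middle}
There are $R_0,r_0,C>0$ such that for $R\ge R_0$ and $R/k\le r\le r_0$,
\[
k^{1-d}\Big|\int_\Omega(\eta_{R/k}-\eta_r)\big(\widetilde\Theta(x,k)-L_dk^d\big)dx\Big|\le C\big(R^{-1/4}+I(r)\big).
\]
\end{prop}

\begin{proof}
Consider first $f=\eta_r-\eta_{r'}$ with $r\le r'\le2r$, which is supported in $\{r\le\delta\le6r\}$. Fix a real $g\in C_c^\infty(B(0,1))$ with $\|g\|=1$, and let $g_x=s^{-d/2}g((\cdot-x)/s)$. Then
\[
4f=\int_{\{r/2\le\delta(x)\le7r\}}\big(((1+f)g_x)^2-((1-f)g_x)^2\big)dx .
\]
Apply \eqref{trace} and Lemma \ref{packet} to $a=(1\pm f)g_x$, and then Lemma \ref{geometry}. This gives
\[
k^{1-d}\Big|\int_\Omega f\,(\widetilde\Theta-L_dk^d)\Big|\le C(kr)^{-1/4}+C\int_{\{r/2\le\delta\le7r\}}\int_{\Sp}\frac{d\omega\,dx}{\ell}.
\]
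The proposition follows by summing over the scales $2^iR/k$.
\end{proof}

\section{Propagation of waves in a Lipschitz domain}\label{sec:prop}

In this section we show that $e^{-it\sqrt H}$ transports waves of frequency $k+O(1)$ along the billiard flow. For fixed $M\ge1$ and $k\ge2M+2$, let $\Pi_M=\one_{[-M,M]}(\sqrt H-k)$, and define $\Pi_M^0$ in the same way from $H_0$.

For $b\in C_c^\infty(\R^{2d})$ let $\Op(b)=b(x,-i\nabla/k)$. We use the standard calculus of these operators \cite[Chapters 4 and 5]{Zw}, and in particular the bound $\limsup_k\|\Op(b)\|\le\sup|b|$. A bounded change of $k$ changes $\Op(b)$ by $O(1/k)$ in norm.

\subsection{A boundary estimate}
Let $[\phi]=\|\phi\|_{L^2(\partial\Omega)}+k^{-1}\|\nabla\phi\|_{L^2(\partial\Omega)}$ in the buckling case, and $[\phi]=\|\phi\|_{L^2(\partial\Omega)}$ in the Dirichlet case. The next lemma rests on Rellich's identity. Its Dirichlet case is the dual form of an estimate of Barnett and Hassell \cite{BH}.

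\begin{lem}\label{rellich}
If $\phi$ is smooth near $\overline\Omega$, then $\|H\Pi_M\phi+\Pi_M\Delta\phi\|\le C_Mk[\phi]$.
\end{lem}

\begin{proof}
We may take all functions real. Suppose first that $\partial\Omega$ is smooth, and let $X$ be a smooth vector field with $X\cdot\nu\ge1$ on $\partial\Omega$. The constants will depend only on $d$, $M$ and $\|X\|_{C^2}$. We must bound $\int_\Omega(w\Delta\phi-\phi\Delta w)$ for $w=\Pi_Mw$ with $\|w\|=1$.

In the Dirichlet case $\|(\Delta+k^2)w\|\le Ck$. Multiplying by $X\cdot\nabla w$ gives $\int_{\partial\Omega}(X\cdot\nu)(\partial_\nu w)^2\le Ck^2$, and Green's formula gives the bound.

In the buckling case $w=-\Delta v$ and $\Delta^2v=-\Delta(k^2v+f)$, where $v,f\in H^2_0(\Omega)$ are smooth up to the boundary, $\|\nabla^2v\|=1$, $\|\nabla v\|\le C/k$ and $\|\nabla f\|\le C$. On the boundary $X\cdot\nabla v=0$ and $\partial_\nu(X\cdot\nabla v)=(X\cdot\nu)\Delta v$. Integrating by parts,
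\begin{align*}
\int_\Omega\Delta^2v\,(X\cdot\nabla v)&=-\frac12\int_{\partial\Omega}(X\cdot\nu)w^2+O(1),\\
\int_\Omega\nabla(k^2v+f)\cdot\nabla(X\cdot\nabla v)&=O\big(k^2\|\nabla v\|^2+\|\nabla f\|\big)=O(1).
\end{align*}
The left-hand sides are equal, so $\|w\|_{L^2(\partial\Omega)}\le C$.

Let $\phi_0$ be the harmonic function with the boundary values of $\phi$. Since $w$ and $\Delta w$ are orthogonal to $\phi_0$,
\[
\int_\Omega(w\Delta\phi-\phi\Delta w)=\int_{\partial\Omega}w\,\partial_\nu(\phi-\phi_0).
\]
Rellich's identity for $\phi_0$ gives
\[
\Big|\int_{\partial\Omega}(X\cdot\nu)|\nabla\phi_0|^2-2(X\cdot\nabla\phi_0)\partial_\nu\phi_0\Big|\le C\int_\Omega|\nabla\phi_0|^2=C\int_{\partial\Omega}\phi\,\partial_\nu\phi_0 .
\]
Separating normal and tangential derivatives, we get $\|\partial_\nu\phi_0\|_{L^2(\partial\Omega)}\le C\|\phi\|_{H^1(\partial\Omega)}$. This settles the smooth case.

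A bounded Lipschitz domain is exhausted by smooth domains $\Omega_i\Subset\Omega$ for which a single field $X$ works, and such that $\int_{\partial\Omega_i}g\to\int_{\partial\Omega}g$ for all continuous $g$ \cite[Theorem 1.12]{Ve}. By the min-max principle, $\sigma_j(\Omega_i)\to\sigma_j$. Along a subsequence the functions $w_j(\Omega_i)$ converge weakly to an admissible choice of the $w_j$, by the compactness of the Sobolev embeddings. The square of the norm to be estimated is $\sum_{|\sqrt{\sigma_j}-k|\le M}|\langle w_j,(\sigma_j+\Delta)\phi\rangle|^2$. So, for fixed $k$, the result follows from the one for $\Omega_i$ with $M+1$ in place of $M$.
\end{proof}

\subsection{One reflection}
Let $u(\tau)$, $0\le\tau\le t$, be a $C^2$ function with values in $L^2(\Omega)$. Applying Duhamel's formula to
\[
(\partial_\tau-i\sqrt H)\Pi_Mu=-2ik\Pi_Mu+\Pi_M(\partial_\tau+ik)u+i(k-\sqrt H)\Pi_Mu,
\]
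we obtain
\begin{equation}\label{duhamel}
\big\|\Pi_M\big(u(t)-e^{-it\sqrt H}u(0)\big)\big\|\le\frac{C_M}k\Big(\sup_\tau\big(\|u\|+\|(\partial_\tau+ik)u\|\big)+\int_0^t\|(\partial_\tau^2+H)\Pi_Mu\|\,d\tau\Big).
\end{equation}

Call a family $u_k$ \emph{tight} if $\lim_{M\to\infty}\limsup_k\|(1-\Pi_M)u_k\|=0$. This holds if $u_k\in C_c^\infty(\Omega)$ and $\|(\Delta+k^2)u_k\|=O(k)$. By density, $ae_{k\omega}$ is tight for every $a\in L^2(\Omega)$, and so is $e^{-it\sqrt H}(ae_{k\omega})$.

For $a\in C_c^\infty$, the plane wave $u=a(x-\tau\omega)e^{ik(\omega\cdot x-\tau)}$ satisfies $\|(\partial_\tau^2-\Delta)u\|+\|(\partial_\tau+ik)u\|=O(1)$. Thus \eqref{duhamel}, tightness and density give
\begin{equation}\label{free}
\big\|e^{-it\sqrt H}(ae_{k\omega})-e^{-itk}a(\cdot-t\omega)e_{k\omega}\big\|\to0
\end{equation}
whenever $a\in L^2$ vanishes outside the open set $\{x:\ x+\tau\omega\in\Omega\text{ for }0\le\tau\le t\}$.

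We say that $(x,\omega)\in S\Omega$ is \emph{$t$-simple} in either of two cases. In the first, $x$ belongs to this open set. In the second, $y=x+s\omega$ is a regular boundary point for some $s\in(0,t)$, we have $0<|\omega\cdot n(y)|<1$, and the segments $\{y+\tau\omega\}$ and $\{y+\tau\omega^*\}$, $|\tau|\le t$, meet $\partial\Omega$ only at $y$. In the second case $\Phi^t(x,\omega)=(y+(t-s)\omega^*,\omega^*)$.

\begin{lem}\label{reflection}
Let $t>0$ and $\omega\in\Sp$, and let $b\in C_c^\infty(\R^{2d})$ be equal to $1$ on an open set $O\subset\Omega\times\R^d$. Suppose that $a\in L^2(\Omega)$ vanishes outside
\[
D=\{x:\ (x,\omega)\text{ is $t$-simple and }\Phi^t(x,\omega)\in O\}.
\]
Then $\|(1-\Op(b))e^{-it\sqrt H}(ae_{k\omega})\|\to0$ as $k\to\infty$.
\end{lem}

\begin{proof}
The functions $a$ for which the conclusion holds form a closed subspace of $L^2(\Omega)$. It therefore suffices to cover $D$, up to a null set, by countably many measurable sets $D'$ such that the conclusion holds on a dense subset of $L^2(D')$. The points with no reflection are handled by \eqref{free}.

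\emph{Step 1: choice of $D'$.} Take parameters $y_0\in\R^d$, $\theta\in\Sp$, $s_0$ and $\eps>0$ from countable dense sets. Put $x_1=y_0+(t-s_0)\theta$ and $r=(2+5t)\eps$, and require that
\[
\mathcal I=(s_0-\eps,s_0+\eps)\Subset(0,t),\qquad B(x_1,2r)\times B(\theta,3\eps)\subset O.
\]
Let $G$ be the set of regular points $y$ such that
\begin{gather}
|y-y_0|<\eps,\qquad|\omega^*(y)-\theta|<\eps,\qquad4\eps\le-\omega\cdot n(y)\le1-\eps,\notag\\
\dist(y+\tau\omega,\partial\Omega)\ge\eps|\tau|,\qquad\dist(y+\tau\theta,\partial\Omega)\ge5\eps|\tau|\qquad(|\tau|\le t).\label{cones}
\end{gather}
The sets $D'=\{y-s\omega:\ y\in G,\ s\in\mathcal I\}$ cover the points of $D$ with one reflection. Indeed, along the two segments in the definition of a simple point, the distance to $\partial\Omega$ is at least a constant times $|\tau|$. For $y\in G$ and $0<\tau\le t$, the points $y+\tau\omega$ and $y-\tau\theta$ lie outside $\overline\Omega$.

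By inner regularity we may replace $G$ by a compact subset. By \eqref{cones}, the map $(y,s)\mapsto y-s\omega$ is then a homeomorphism of $G\times\R$ onto a closed set $Z$. So it suffices to consider $a=a_0\one_Z$, where $a_0\in C_c^\infty(\Omega)$ and $Z\cap\supp a_0\subset D'$. For such $a$, the function $a(\cdot-t\omega)$ vanishes in $\Omega$. Moreover, if $x\in\partial\Omega$, $0\le\tau\le t$ and $a(x-\tau\omega)\ne0$, then $x\in G$ and $\tau\in\mathcal I$, by \eqref{cones}.

\emph{Step 2: the reflected wave.} For $y\in G$ let $\zeta=i\omega'-|\omega'|n$. Define the reflection coefficient by $\mathsf r=-1$ in the Dirichlet case. In the buckling case put
\begin{equation}\label{coefficient}
\mathsf r=\frac{i|\omega\cdot n|-|\omega'|}{i|\omega\cdot n|+|\omega'|},\qquad\text{so that}\qquad i\omega+i\mathsf r\omega^*-(1+\mathsf r)\zeta=0 .
\end{equation}
Let $\psi\in C_c^\infty(B(\theta,2\eps))$ be equal to $1$ on $B(\theta,\eps)$, and set
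\[
K(s,x)=(2\pi)^{-d}\int\psi(\xi)e^{i(\xi\cdot x-s|\xi|)}d\xi.
\]
On $\supp\psi$ we have $|\xi/|\xi|-\theta|\le4\eps$. Integration by parts therefore gives
\begin{equation}\label{decay}
|K|+|\nabla K|\le C_J(1+|s|+|x|)^{-J}\qquad\text{if }|x-s\theta|\ge5\eps|s|.
\end{equation}
With $c(s,y)=\mathsf r(y)|\omega\cdot n(y)|\,a(y-s\omega)$, define
\[
u^*(\tau,x)=k^d\int_G\int_{\mathcal I}K\big(k(\tau-s),k(x-y)\big)c(s,y)e^{ik(\omega\cdot y-s)}ds\,dS(y).
\]
This function solves the wave equation on all of $\R^d$. If $\widetilde K$ is defined like $K$ with $|\psi|^2$ in place of $\psi$, Plancherel's theorem gives
\[
\|u^*(\tau)\|^2\le Ck^d\iint_{(G\times\mathcal I)^2}\big|\widetilde K\big(k(s'-s),k(y'-y)\big)\big|\le C .
\]
The last step uses \eqref{cones} and the bound \eqref{decay} for $\widetilde K$. Applying $\partial_\tau+ik$ to $u^*$ replaces $c$ by $\partial_sc$. Hence $\|(\partial_\tau+ik)^Ju^*\|\le C_J$, and so $\|(\Delta+k^2)u^*\|=\|(\partial_\tau^2+k^2)u^*\|=O(k)$.

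By \eqref{cones} and \eqref{decay}, $u^*(0)$ is $O(k^{-\infty})$ in $L^2(\Omega)$, and $u^*(t)$ is $O(k^{-\infty})$ in $H^1$ outside $B(x_1,r)$. The Fourier transform of $u^*(t)$ is supported in $kB(\theta,2\eps)$. Consequently
\begin{equation}\label{located}
u^*(t)\text{ is tight},\qquad\|(1-\Op(b))u^*(t)\|\to0 .
\end{equation}

We claim that for $0\le\tau\le t$, boundedly and for almost every $x\in\partial\Omega$,
\begin{equation}\label{trace1}
e^{-ik(\omega\cdot x-\tau)}\big(u^*,k^{-1}\nabla u^*\big)(\tau,x)\to a(x-\tau\omega)\,\mathsf r(x)\,\big(1,i\omega^*(x)\big).
\end{equation}
For $x\in\partial\Omega$, the bound \eqref{decay} applies to the whole integrand, by \eqref{cones}. This gives boundedness, and the limit $0$ if $x\notin G$. Now let $x\in G$ be a Lebesgue point of $\one_G$ and of $n$. Rescaling the graph coordinates around $x$, and the time around $\tau$, by the factor $k$, we find that the first component converges to
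\[
c(\tau,x)\int_\R\int_{n^\perp}K(-s,-Y)e^{i(\omega\cdot Y-s)}dY\,ds=c(\tau,x)\frac{\psi(\omega^*)}{|\omega\cdot n|}.
\]
The equality is Fourier inversion in the variables $(\xi-(\xi\cdot n)n,|\xi|)$. These are coordinates on $\supp\psi$, because $\xi\cdot n\ge\eps$ there. For the gradient, $\psi$ is replaced by $i\xi\psi$. Since $\psi(\omega^*)=1$, this proves \eqref{trace1}.

\emph{Step 3: a harmonic correction.} Let $\mathcal N$ be the fundamental solution of $-\Delta$, and let $K_0(X)=((\theta\cdot\nabla)^2\mathcal N)(X+\theta)$. The Fourier transform of $\mathcal N$ along $n^\perp$ is $e^{-|\xi'||X\cdot n|}/(2|\xi'|)$ at frequencies $\xi'\ne0$. So for $X$ near $0$,
\[
\int_{n^\perp}K_0(X-Y)e^{i\omega\cdot Y}dY=\gamma e^{\zeta\cdot X},\qquad\gamma=\frac{(\theta\cdot\zeta)^2e^{\theta\cdot\zeta}}{2|\omega'|}.
\]
On $G$ we have $|\omega'|\ge\sqrt\eps$ and $\theta\cdot n\ge3\eps$, so $|\gamma|$ is bounded away from zero. Put
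\[
q(\tau,x)=-k^{d-1}\int_GK_0(k(x-y))\,\frac{1+\mathsf r(y)}{\gamma(y)}\,a(y-\tau\omega)e^{ik(\omega\cdot y-\tau)}dS(y).
\]
In the Dirichlet case $q=0$. For large $k$, the poles $y-\theta/k$ are at distance at least $5\eps/k$ from $\overline\Omega$. Hence $q$ is harmonic near $\overline\Omega$, and $\Pi_Mq=0$. For the same reason $K_0$ and $\nabla K_0$, evaluated at $k(x-y)$, are bounded by $C(1+k|x-y|)^{-d}$ for $x\in\overline\Omega$. The argument for \eqref{trace1} now gives, in the same sense,
\begin{equation}\label{trace2}
e^{-ik(\omega\cdot x-\tau)}\big(q,k^{-1}\nabla q\big)(\tau,x)\to-a(x-\tau\omega)\,(1+\mathsf r(x))\,\big(1,\zeta(x)\big).
\end{equation}

\emph{Step 4: conclusion.} Choose $a_l\in C_c^\infty(\Omega)$ with $|a_l|\le|a_0|$ and $a_l\to a$ everywhere. Let
\[
u=a_l(x-\tau\omega)e^{ik(\omega\cdot x-\tau)}+u^*.
\]
By \eqref{coefficient}, \eqref{trace1} and \eqref{trace2},
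\[
\limsup_{k\to\infty}\int_0^t[u+q]\,d\tau\le2\int_0^t\|(a_l-a)(\cdot-\tau\omega)\|_{L^2(\partial\Omega)}d\tau ,
\]
and the right-hand side tends to $0$ as $l\to\infty$. Moreover,
\[
(\partial_\tau^2+H)\Pi_Mu=\Pi_M(\partial_\tau^2-\Delta)u+(H\Pi_M+\Pi_M\Delta)(u+q).
\]
By Lemma \ref{rellich}, this has norm at most $C_l+C_Mk[u+q]$. We insert this bound in \eqref{duhamel}, and let first $k\to\infty$ and then $l\to\infty$. The result is that $\Pi_M\big(u^*(t)-e^{-it\sqrt H}(ae_{k\omega})\big)\to0$ for every $M$. Both terms are tight, so their difference tends to zero. The lemma follows from \eqref{located}.
\end{proof}

\subsection{Many reflections}
A reflected wave is no longer a plane wave. To iterate Lemma \ref{reflection}, we average over $\omega$ and expand in plane waves again after each step.

For families of operators $A=(A_k)$ on $L^2(\R^d)$, define the seminorm
\[
\tn A=\limsup_{k\to\infty}k^{(1-d)/2}\|A_k\|_{\rm HS},
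\]
and write $A\equiv A'$ if $\tn{A-A'}=0$. For $a\in L^2(S\Omega)$ let
\[
W_M(a)f(x)=(2\pi)^{-d/2}\int_{||\xi|-k|\le M}a\big(x,\xi/|\xi|\big)e^{i\xi\cdot x}f(\xi)\,d\xi .
\]
Then $\tn{W_M(a)}^2=2M(2\pi)^{-d}\|a\|^2$. For a measurable set $E\subset S\Omega$, let $\mathfrak H(E)$ be the closed linear span, for $\tn\cdot$, of the families $W_M(a)V$ with $M\ge1$, $a\in L^2(E)$ and $\sup_k\|V_k\|<\infty$.

\begin{prop}\label{egorov}
\textup{(i)} If $E\cap E'$ is a null set, $A\in\mathfrak H(E)$ and $A'\in\mathfrak H(E')$, then $k^{1-d}\Tr(A'^*A)\to0$.

\textup{(ii)} For every $t>0$, $e^{-it\sqrt H}\mathfrak H(E)\subset\mathfrak H(\Phi^tE)$.
\end{prop}

\begin{proof}
For real $b\in C_c^\infty(\R^{2d})$ we have $\Op(b)W_M(a)\equiv\Op(b)^*W_M(a)\equiv W_M(ba)$. This holds for smooth $a$ by the symbolic calculus, and for all $a$ by density. In (i) we may assume, by density, that $A=W_M(a)V$ and $A'=W_{M'}(a')V'$, where $a$ and $a'$ have disjoint compact supports. It then suffices to take $b=1$ on the first support and $b=0$ on the second.

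For (ii), suppose first that all points of $E$ are $t$-simple. It is enough to show that $A=e^{-it\sqrt H}W_M(a)$ lies in $\mathfrak H(F)$ when $F\subset\Phi^tE$ is compact and $a\in L^2(\Phi^{-t}F)$. Choose $b_l\in C_c^\infty(\Omega\times\R^d)$ with values in $[0,1]$, equal to $1$ near $F$, and with supports decreasing to $F$. Choose $\chi\in C_c^\infty(\Omega)$ with values in $[0,1]$, equal to $1$ near the projection of $\supp b_1$. We apply Lemma \ref{reflection} for each $\omega$, at the frequencies $k+\lambda$ with $|\lambda|\le M$. Dominated convergence in $(\lambda,\omega)$ gives
\[
A\equiv\Op(b_l)A\equiv\Op(b_l)\chi A .
\]

Let $\eps>0$. Approximate $a$ by a finite sum $a_1$ of products of a function in $C_c^\infty(\Omega)$ and a bounded function of $\omega$. The family $W_M(a_1)$ is bounded in operator norm. By \eqref{quasi}, we can choose $a_1$ and $M'$ so that the bounded family $A'=\Pi_{M'}e^{-it\sqrt H}W_M(a_1)$ satisfies $\tn{A-A'}<\eps$.

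Caccioppoli's inequality gives $\|(H_0-k^2)\chi\Pi_{M'}\|\le Ck$. Hence $\tn{(1-\Pi^0_{M''})\chi A'}<\eps$ for a large $M''$, independent of $l$. Comparing kernels, we see that $\Op(b_l)\Pi^0_{M''}\equiv W_{M''}(b_l)\mathcal F$. Altogether,
\[
\tn{A-W_{M''}(b_l)\mathcal F\chi A'}\le2\eps\qquad\text{for all }l.
\]
Letting $l\to\infty$ replaces $b_l$ by $\one_F$. Thus $A\in\mathfrak H(F)$.

Now let $E$ be arbitrary. Almost every trajectory has finitely many reflections in $[0,t]$. These occur at regular points, are neither tangential nor normal, and do not take place at rational multiples of $t$. So $E$ is, up to a null set, the union of the sets $E_m$ of those $(x,\omega)\in E$ for which $\Phi^{it/m}(x,\omega)$ is $(t/m)$-simple for all $0\le i<m$. We apply the first case $m$ times to $E_m$. Since $\mathfrak H(E)$ is the closed span of the spaces $\mathfrak H(E_m)$, this proves (ii).
\end{proof}

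\section{Two-term asymptotics}\label{sec:proof}

We now estimate the spectral function away from the boundary, and then combine the three zones.

\subsection{The interior}

\begin{prop}\label{interior}
Let $\mathcal B\subset\Omega$ be an open ball of diameter $\eps\le t_0:=\dist(\mathcal B,\partial\Omega)$. For real $\chi\in C_c^\infty(\mathcal B)$ let $\mathcal R_\chi(k)=\int\chi^2(\widetilde\Theta(x,k)-L_dk^d)dx$. Then
\[
\limsup_{k\to\infty}k^{1-d}|\mathcal R_\chi(k)|\le\frac\pi{(2\pi)^d}\int_{S\Omega}\frac{\chi(x)^2}{T(x,\omega)-\eps}\,dx\,d\omega,
\qquad\int_0^k\mathcal R_\chi(k')\,dk'=o(k^d).
\]
\end{prop}

Note that $T-\eps\ge t_0$ on $\mathcal B\times\Sp$, since $T\ge\ell\ge2t_0$ there.

\begin{proof}
\emph{Step 1: smoothing.} Let $\varphi$ be a real even Schwartz function with $\int\varphi=1$ and with Fourier transform supported in $(-t_0,t_0)$. Put $\Psi(\lambda)=\int_\lambda^\infty\varphi$ and $f_0=\one_{(-\infty,0)}-\Psi$. The function $f_0$ decreases rapidly and has integral zero.

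For $|t|<t_0$, finite propagation speed and uniqueness give $\cos(t\sqrt H)(\chi e_\xi)=\cos(t\sqrt{H_0})(\chi e_\xi)$. The function $\Psi(\lambda-k)-\Psi(\lambda+k)$ is even in $\lambda$, with Fourier transform supported in $(-t_0,t_0)$. So it acts on $\chi e_\xi$ in the same way for $\lambda=\sqrt H$ and for $\lambda=\sqrt{H_0}$.

By \eqref{quasi}, for every rapidly decreasing $f$ and all real $k$,
\begin{equation}\label{tails}
|\langle\chi e_\xi,f(\sqrt H-k)\chi e_\xi\rangle|\le C_J(1+||\xi|-k|)^{-J},
\end{equation}
and likewise for $H_0$. In particular, the terms with $\Psi(\lambda+k)$ are negligible in \eqref{trace}. The term with $f_0(\sqrt{H_0}-k)$ equals $(2\pi)^{-d}\|\chi\|^2\int f_0(|\xi|-k)d\xi=o(k^{d-1})$. Therefore
\begin{equation}\label{smoothed}
\mathcal R_\chi(k)=(2\pi)^{-d}\int\langle\chi e_\xi,f_0(\sqrt H-k)\chi e_\xi\rangle d\xi+o(k^{d-1}).
\end{equation}
The function $f_0$ has a rapidly decreasing primitive. Integrating \eqref{smoothed} in $k$ and using \eqref{tails}, we obtain the second assertion.

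Call a measurable set $E\subset\mathcal B\times\Sp$ a \emph{tube} if it is a union of oriented chords of $\mathcal B$. For bounded $f$ put
\[
\Sigma(E,f)=k^{1-d}\Tr\big(W_M(\chi\one_E)^*f(\sqrt H-k)W_M(\chi\one_E)\big).
\]
By \eqref{tails} and \eqref{smoothed},
\begin{equation}\label{truncated}
k^{1-d}\mathcal R_\chi(k)=\Sigma(\mathcal B\times\Sp,f_0)+O(1/M)+o(1).
\end{equation}

\emph{Step 2: $\Sigma(E,f)$ is finitely additive in $E$, up to $o(1)$.} It suffices to show that, for disjoint tubes $E$ and $E'$, the trace norm of $W_M(\chi\one_E)W_M(\chi\one_{E'})^*$ is $o(k^{d-1})$. By approximation in $L^2$, we may replace $\one_E$ and $\one_{E'}$ by smooth real functions $g$ and $g'$ of the oriented line, with disjoint compact supports. The kernel of the operator is then
\[
(2\pi)^{-d}\chi(x)\chi(x')\int_{k-M}^{k+M}\int_{\Sp}g(x,\omega)g'(x',\omega)e^{i\rho\omega\cdot(x-x')}d\omega\,\rho^{d-1}d\rho .
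\]
On the support of the integrand, the component of $x-x'$ orthogonal to $\omega$ is bounded away from zero. Integration by parts in $\omega$ shows that the kernel and its derivatives are $O(k^{-\infty})$. So is the trace norm.

\emph{Step 3: no returns before the period.} Let $E$ be a tube on which $T\ge\tau+\eps$, where $t_0\le\tau<\infty$. The function
\[
\Gamma_E(t)=(2\pi)^{-d}\int_E\chi(x)\chi(x-t\omega)\,dx\,d\omega
\]
is smooth, even, and supported in $(-\eps,\eps)$. We claim that
\begin{equation}\label{wavetrace}
\Sigma(E,e^{-it\,\cdot})\to\Gamma_E(t)\int_{-M}^Me^{-it\lambda}d\lambda\qquad(|t|\le\tau).
\end{equation}
By conjugation we may take $t\ge0$. For $t<\eps$ the claim follows from \eqref{free} and dominated convergence.

For $\eps\le t\le\tau$, partition $E$ into finitely many tubes $E_i$, and let $Y=\bigcup_i(E_i\cap\Phi^{-t}E_i)$. By Proposition \ref{egorov},
\[
k^{1-d}\Tr\big(W_M(\chi\one_{E_i})^*e^{-it\sqrt H}W_M(\chi\one_{E_i\setminus Y})\big)\to0.
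\]
Step 2 and the Cauchy--Schwarz inequality then give $\limsup_k|\Sigma(E,e^{-it\,\cdot})|\le C_{M,\chi}|Y|^{1/2}$. Take a nested sequence of partitions that eventually separates any two chords. The sets $Y$ decrease. A point of their intersection satisfies $\Phi^t(x,\omega)=(x+s\omega,\omega)$ with $|s|<\eps$, and so has period at most $t-s<\tau+\eps$. There is no such point in $E$. Hence $|Y|\to0$, and \eqref{wavetrace} follows.

\emph{Step 4: conclusion.} The functions $f_\tau^\pm=\mathsf B_\tau^\pm-\Psi$ are integrable, with Fourier transforms supported in $[-\tau,\tau]$. By \eqref{beurling}, $f_\tau^-\le f_0\le f^+_\tau$ and $\int f_\tau^\pm=\pm\pi/\tau$. Fourier inversion and \eqref{wavetrace} give
\[
\lim_{k\to\infty}\Sigma(E,f^\pm_\tau)=\int_{-M}^M(f_\tau^\pm*\gamma_E)(\lambda)\,d\lambda,\qquad\gamma_E(\lambda)=\frac1{2\pi}\int\Gamma_E(t)e^{-it\lambda}dt .
\]
As $M\to\infty$, this tends to $\pm\pi\Gamma_E(0)/\tau$.

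Partition $\mathcal B\times\Sp$, up to a null set, into finitely many tubes $E_i$ on which $T\ge\tau_i+\eps$, with $t_0\le\tau_i<\infty$. From \eqref{truncated}, Step 2 and the monotonicity of $\Sigma$ in $f$, we get
\[
\limsup_{k\to\infty}k^{1-d}|\mathcal R_\chi(k)|\le\pi\sum_i\frac{\Gamma_{E_i}(0)}{\tau_i}.
\]
Since $T$ is constant on chords, we can choose the partition so that $\sum_i\tau_i^{-1}\one_{E_i}$ is uniformly close to $(T-\eps)^{-1}$. This proves the first assertion.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{main} and \ref{dirichlet}]
Let $\mathcal R(k)=N(k^2)-L_d|\Omega|k^d+\kappa L_{d-1}|\partial\Omega|k^{d-1}$. For $R/k\le r$ we have
\begin{align*}
N(k^2)-L_d|\Omega|k^d={}&\int_\Omega(1-\eta_{R/k})(\Theta-L_dk^d)-\int_\Omega\eta_{R/k}Q\\
&+\int_\Omega(\eta_{R/k}-\eta_r)(\widetilde\Theta-L_dk^d)+\int_\Omega\eta_r(\widetilde\Theta-L_dk^d).
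\end{align*}
We apply Proposition \ref{layer}, the bound \eqref{bergman} and Proposition \ref{middle} to the first three terms. Since $\eta_r$ is the square of a smooth function, it is a finite sum $\sum_i\chi_i^2$, where each $\chi_i$ is as in Proposition \ref{interior} and $\eps$ is arbitrarily small. Letting $k\to\infty$ and then $R\to\infty$, we obtain
\begin{equation}\label{reduction}
\limsup_{k\to\infty}k^{1-d}\Big|\mathcal R(k)-\sum_i\mathcal R_{\chi_i}(k)\Big|\le CI(r).
\end{equation}
Now apply Proposition \ref{interior}, and let $\eps\to0$ and then $r\to0$. By \eqref{santalo},
\[
\limsup_{k\to\infty}k^{1-d}|\mathcal R(k)|\le\frac{\pi}{(2\pi)^d}\int_{S\Omega}\frac{dx\,d\omega}T=L_{d-1}|\partial\Omega|\sum_{m\ge3}\frac{p_m}{2m}.
\]
Since $\sum_mp_m\le1$, this is \eqref{main-ineq}. The remaining assertions follow because $\kappa\ge\frac14>\frac16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{riesz}]
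By Theorem \ref{main}, $|\mathcal R(k)|\le Ck^{d-1}$ for all $k>0$. By \eqref{reduction} and Proposition \ref{interior}, $\int_0^k\mathcal R(k')dk'=o(k^d)$. So the functions $s\mapsto k^{1-d}\mathcal R(ks)$ are uniformly bounded on $(0,1)$, and their integrals over every subinterval tend to zero. Hence their integrals against any function in $L^1(0,1)$ tend to zero. The theorem follows from the identity
\[
R_p(k^2)=2pk^{2p}\int_0^1s(1-s^2)^{p-1}N(k^2s^2)\,ds .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
We have $\sigma_j\ge\lambda_j$ for all $j$ (see \cite{BLPS}). On any open set, the Dirichlet spectral function satisfies $|\Theta(x,k)-L_dk^d|\le C_dk^d(1+k\delta(x))^{-1}$ \cite[Section 2]{FL}. Together these give the upper bound for $N$.

By Theorem \ref{main} and scaling, a cube of side $l$ has at least $(kl)^d\big(L_d-C_d(1+kl)^{-1}\big)$ buckling eigenvalues below $k^2$, for all $k>0$. By the min-max principle, $N(k^2)$ is at least the sum of these numbers over the cubes of a Whitney decomposition of $\Omega$. On each such cube $\delta$ is comparable to $l$, which gives the lower bound.
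\end{proof}

\end{document}
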